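\documentclass[12pt]{amsart}

\usepackage{times,amsfonts,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\HD}{\mathrm{HD}}

\begin{document}
\title[Non-uniformly hyperbolic horseshoes of any dimension]{Non-uniform hyperbolicity after homoclinic bifurcations of weakly dissipative horseshoes of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study first homoclinic and heteroclinic tangencies for an open set of surface horseshoes which contains dissipative horseshoes of every dimension smaller than two. For almost every $C^2$ (or $C^{2+\alpha}$) unfolding, and for a set of parameters of density one, we show that all invariant measures are of saddle type with exponents bounded away from zero, that Lebesgue measure escapes exponentially fast, and that the stable and unstable sets have Hausdorff dimension smaller than two.
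\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}\label{s.intro}

Palis and Yoccoz \cite{PY09} proved that a heteroclinic bifurcation of a horseshoe of dimension slightly larger than one creates, for most parameters, neither attractors nor repellors. They expected the same for every dimension smaller than two, and for homoclinic bifurcations \cite[Subsections 1.1 and 1.2]{PY09}. The obstacle they point out is the recurrence of orbits near tangencies of higher order.

In this article we prove a probabilistic version of this conjecture, with no restriction on the dimension, for horseshoes whose Jacobian is not too far from one. We first describe the setting.

\subsection{First bifurcations of thick horseshoes}\label{ss.setting}
Let $(f_t)$ be a $C^2$ family of orientation-preserving diffeomorphisms of a compact oriented surface. Let $K$ be a horseshoe of $f_0$ with transverse dimensions $d_s^0,d_u^0<1$, and let $p_s,p_u\in K$ be periodic points, possibly equal. We assume that $W^s(p_s)$ and $W^u(p_u)$ have a quadratic tangency at a point $q\notin K$, which unfolds with positive speed.

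We require this to be a \emph{first} tangency, in the following sense. There is a Markov partition of $K$ by disjoint rectangles, with union $R$. For $t>0$, the two invariant manifolds bound a \emph{parabolic tongue} which starts in $R$, passes near $q\notin R$, and comes back to $R$. On the union $\widehat R$ of $R$ and these iterates of the tongue, the dynamics consists of the Markov transitions and of the passage along the tongue. For heteroclinic tangencies, this picture follows from the isolation of $K\cup\mathcal O(q)$ (see \cite[Section 2]{PY09} or \cite[Subsection 2.3]{MP}). For homoclinic tangencies we take it as the definition. The classical examples are in \cite[Chapter 5]{PT93}.

The picture persists for $g$ close to $f_0$, and we put
$$\Lambda_g=\bigcap_{n\in\mathbb Z}g^{-n}(\widehat R),\qquad W^s(\Lambda_g)=\{z:\mathrm{dist}(g^n(z),\Lambda_g)\to0\text{ as }n\to+\infty\}.$$
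The set $W^u(\Lambda_g)$ is defined in the same way with $g^{-1}$.

If $d_s^0+d_u^0<1$, then $\Lambda_{f_t}$ is uniformly hyperbolic for a set of parameters of density one at $0$ \cite{PT87}. This typically fails when $d_s^0+d_u^0>1$ \cite{PY94}. In the latter case, one has the following result.

\begin{theorem}[\cite{PY09}, \cite{MP}]\label{t.PY}
Suppose that the family is $C^\infty$, that $p_s$ and $p_u$ lie in distinct orbits, and that
\begin{equation}\label{e.PY}
(d_s^0+d_u^0)^2+(\max\{d_s^0,d_u^0\})^2<d_s^0+d_u^0+\max\{d_s^0,d_u^0\}.
\end{equation}
Then $W^s(\Lambda_{f_t})$ and $W^u(\Lambda_{f_t})$ have Hausdorff dimension smaller than $2$ for a set of parameters of density one at $0$.
\end{theorem}

Palis and Yoccoz constructed the parameters and showed that these two sets have zero area. The bound on the dimension is due to Matheus and Palis, and the exact dimension is computed in \cite{MPY} in a smaller range. Condition \eqref{e.PY} forces $\HD(K)<6/5$.

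\subsection{Statement of the main result}
We say that $K$ is \emph{$\alpha$-conservative} if every periodic point $p\in K$, of period $n$ and unstable eigenvalue $\mu(p)$, satisfies
\begin{equation}\label{e.nearcons}
\big|\log\det Df_0^n(p)\big|\leq\alpha\log|\mu(p)|.
\end{equation}

Fix a small chart $(x,y)$ centered at $q$ in which the direction of tangency is horizontal. Let $\mathcal B^r$ be the space of $C^r$ functions supported in a fixed small disc around $q$. For small $V\in\mathcal B^r$, consider the family
$$g_{t,V}=T_V\circ f_t,\qquad T_V(x,y)=(x,y+V(x,y)).$$
It has the same horseshoes as $(f_t)$, and it unfolds a first tangency at a parameter $t_V$ close to $0$.

We use \emph{almost every} in the sense of prevalence \cite{HSY92}: there is a Radon probability on $\mathcal B^r$ for which every translate of the exceptional set is null. In particular, the non-exceptional functions are dense.

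\begin{theorem}\label{t.main}
For every $d<1$ there is $\alpha>0$ with the following property. In the setting of Subsection \ref{ss.setting}, suppose that $d_s^0,d_u^0\leq d$ and that $K$ is $\alpha$-conservative. Let $2\leq r\leq2+\alpha$. Then there is $\chi>0$ such that, for almost every sufficiently small $V\in\mathcal B^r$, there is a set of parameters $\mathcal P$ with
$$\Leb_1\big((t_V,t_V+\varepsilon]\setminus\mathcal P\big)\leq\varepsilon^{1+\alpha}\quad\text{for all small }\varepsilon>0,$$
and such that the following hold for $g=g_{t,V}$, $t\in\mathcal P$.
\begin{itemize}
\item[(a)] Every ergodic measure on $\Lambda_g$ has one Lyapunov exponent $\geq\chi$ and one Lyapunov exponent $\leq-\chi$.
\item[(b)] There is a neighborhood of $\widehat R$ such that the points which stay in it for $T$ forward iterates, or for $T$ backward iterates, have area at most $e^{-\chi T}$ for all large $T$.
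\item[(c)] $\HD(W^s(\Lambda_g))\leq2-\chi$ and $\HD(W^u(\Lambda_g))\leq2-\chi$.
\end{itemize}
In particular, all periodic orbits of $\Lambda_g$ are saddles, and $\Lambda_g$ contains no attractor and no repellor.
\end{theorem}

\begin{remark}
The hypotheses on $K$ hold in a $C^1$ neighborhood of any horseshoe on which the map preserves area. So they cover open sets of area-contracting horseshoes of every dimension in $(0,2)$. A homoclinic bifurcation of such a horseshoe creates sinks for parameters arbitrarily close to $t_V$, and it is the source of the Newhouse phenomenon (see \cite{N79}, \cite{PT93}). By Theorem \ref{t.main}, the parameters with at least one sink in $\Lambda_g$ have density zero. Note also that (a) and (b) are exponential estimates. The bound in \cite{PY09} for the width of a strip in terms of its number of iterates is stretched exponential.
\end{remark}

\begin{remark}
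Theorem \ref{t.main} falls short of the full conjecture in two ways. First, it concerns almost every family of class $C^{2+\alpha}$, not every smooth family. Lemma \ref{l.gauss} needs independent perturbations of size nearly $\rho^2$ at each scale $\rho$. Second, it assumes \eqref{e.nearcons}, which enters in Lemma \ref{l.decay} and in Section \ref{s.end}. We do not construct the stable lamination of \cite{PY09}, and we do not compute the exact dimensions.
\end{remark}

\begin{remark}
Prevalence was applied to periodic orbits by Kaloshin and Hunt \cite{KH07}, and to homoclinic tangencies by Gorodetski and Kaloshin \cite{GK07}, who treat sinks making a limited number of passages near the tangency. Theorem \ref{t.main} has no such limit. Our perturbation is chosen once and the map is then iterated deterministically, whereas the noise in \cite{BXY17} is renewed at each iterate. The recent proofs of positive entropy for the standard map \cite{OAI26}, \cite{S26} control a set of orbits of positive area, whereas (a) concerns all orbits.
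\end{remark}

\subsection{Outline of the proof of the main result}
We describe an orbit by its successive visits to the tongue, which we call \emph{sites}. With the implicit formalism of \cite{PY09}, the linearized orbit equations form a Jacobi matrix, as they do for twist maps \cite{MM83}. The expansion along the orbit is roughly $e^{N-\Delta}$. Here $e^N$ is the expansion collected in the horseshoe, and $e^{-\Delta}$ is the determinant of the matrix. We want to show that $\Delta$ is at most a fixed fraction of $N$.

We pass through a decreasing sequence of scales $\rho$. At each scale we remove, by a Schur complement, the sites where the orbit is already hyperbolic. The remaining \emph{active} sites are tangencies with angle about $\rho$ or less. This procedure is borrowed from the theory of localization \cite{FS83}, \cite{IM16}, and the sites are selected by the maximal volume principle \cite{GT01}. Tangencies of higher order need no classification.

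When $\rho$ is replaced by $\lambda\rho$, each active site adds $\log(1/\lambda)$ to $\Delta$. We play two facts against each other. First, near a tangency the past of an orbit determines its future, and conversely. So we can build two probability distributions on pieces of orbits, one read forwards and one read backwards, which gain by conditioning at each active site. Second, a given past and a given future remain tangent with probability about $\lambda^2$ only. A supermartingale argument then shows that the product of the two gains is at least $\lambda^{-2}$ per step, on average over the life of each site. Both distributions start from $e^{-\theta N}$, where $d<\theta<1$, and they never exceed $1$. Hence $\Delta\leq\theta N$, up to small errors.

The second fact can fail when the orbit passes twice through almost the same point, because the two effects of the perturbation may cancel. In that case the position of the tangency is known in advance. Since orientation is preserved, the effects on the \emph{angle} cannot cancel. This gives a probability $\lambda$, which we use twice, once for the past and once for the future.

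\subsection{Organization of the article}
Section \ref{s.prelim} sets up the objects above and states the main estimate. Section \ref{s.geom} shows that this estimate at one scale controls the geometry at that scale. Section \ref{s.prob} proves the estimate by induction on the scale. Theorem \ref{t.main} is deduced in Section \ref{s.end}.

\section{Preliminaries}\label{s.prelim}

Throughout, $|t|$ and $\|V\|_{C^2}$ are small, and $g=g_{t,V}$. A multiplicative constant $C$ may depend on the family $(f_t)$, unless it is said to be absolute. A constant $C$ in an exponent is always absolute.

\subsection{Return maps}
Consider an orbit which starts near $q$, follows an itinerary $w$ in the (slightly enlarged) rectangles, and returns near $q$. The vertical direction of the chart is transverse to both invariant manifolds. So the return is affine-like in the sense of \cite[Section 3]{PY09}: the point $(x,y)$ returns at $(x',y')$ with itinerary $w$ if and only if
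$$y=A_w(x,x'),\qquad y'=B_w(x,x').$$
These functions are defined on a fixed square around the origin. We have $B_w=\widehat B_w+V(x',\widehat B_w)$, where $A_w$ and $\widehat B_w$ do not depend on $V$.

Let $P_w$ and $Q_w$ be the widths of the vertical and horizontal cylinders of $w$. Bounded distortion says that $A_w$ and $B_w$ are uniformly bounded in $C^2$ and that
\begin{equation}\label{e.dist}
|\partial_2A_w|\asymp P_w,\quad|\partial_1B_w|\asymp Q_w,\quad|D\partial_2A_w|\leq CP_w,\quad|D\partial_1B_w|\leq CQ_w.
\end{equation}
We call $N_w=-\frac12\log(P_wQ_w)$ the \emph{length} of $w$. It is comparable to the number of iterates. We need three further standard facts.

\smallskip
(R1) \emph{The slopes of the curves $y=A_w(\cdot,x')$ form a uniformly Lipschitz function on the union of these curves, over all $w$ and $x'$. The same holds for the curves $y=B_w(x,\cdot)$.}

Indeed, follow two points at distance $\delta$ until their itineraries separate or end, say at time $m$. Let $P_i,Q_i$ be the widths of the common word of $i$ letters. At time $i$ the points are at distance at most $C\delta/P_i$. Pulling back from time $i$ contracts angles by $CP_iQ_i$. If the itineraries separate, then $P_m\leq C\delta$, and otherwise the final directions coincide. So the slopes differ by at most $C\delta\sum_{i\leq m}Q_i$.

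\smallskip
(R2) \emph{Let $\theta>d$. The returns which start $\delta$-close to $W^s(p_s)$ and end $\delta$-close to $W^u(p_u)$ satisfy $P_w,Q_w\leq C\delta$ and $\sum_we^{-\theta N_w}\leq C\delta^\theta$.}

Indeed, such words begin with a prescribed block following $p_s$ and end with one following $p_u$. The sums of $P_w^\theta$ and of $Q_w^\theta$ over all words converge. The bound follows by Cauchy--Schwarz.

\smallskip
(R3) \emph{The Jacobian $-\partial_1B_w/\partial_2A_w$ of a return is positive, and lies between $e^{-2\alpha N_w}$ and $e^{2\alpha N_w}$ when $N_w$ is large.}

This follows from \eqref{e.nearcons} and the closing lemma. Up to a constant factor, the same bound holds along any piece of orbit in the rectangles.

\subsection{Scales and random perturbations}
Fix $\theta$ with $\max\{d,3/4\}<\theta<1$, and put
$$c=\frac{1-\theta}{10},\qquad\nu=\frac c6,\qquad D=\frac{500}c.$$
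Let $\eta>0$ be small in terms of $c$, and let $\alpha=\eta^3$. Define
$$s_k=(1+\eta)^k,\quad\rho_k=e^{-s_k},\quad\lambda_k=\rho_k^{\eta},\quad\Theta_k=\rho_k^{-\eta^2},\quad\widetilde\rho_k=\rho_k\lambda_k^{-15}.$$
Thus $\rho_{k+1}=\rho_k\lambda_k$. We drop the index $k$ when the level is clear.

At level $k$, both $X\lesssim Y$ and $X=O(Y)$ mean that $|X|\leq\Theta^CY$. All levels will be large. So constants, powers of $s$, and $16^k$ are smaller than any fixed positive power of $\Theta$. Moreover $\Theta^C\leq\lambda^{-\nu/4}$, because $\eta$ is small.

Let $\Gamma_1,\Gamma_2,\dots$ be independent stationary centered Gaussian fields on $\mathbb R^2$ with spectral density $(1+|\omega|^2)^{-3-2\alpha}$. Their Cameron--Martin space is the Sobolev space $H^{3+2\alpha}$. For $\alpha'<2\alpha$, their $C^{2+\alpha'}$ norms on a unit square have Gaussian tails. Let $\chi_0$ be a smooth cutoff, supported in our disc and equal to $1$ near $q$. Given any $V_0\in\mathcal B^2$, put
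\begin{equation}\label{e.V}
V=V_0+\sum_{k\geq1}V_k,\qquad V_k(z)=\chi_0(z)\,\rho_k^{2+2\alpha}\,\Gamma_k(z/\rho_k).
\end{equation}
The series converges almost surely in $C^{2+\alpha}$, and its law is Radon. It suffices to prove that the conclusion of Theorem \ref{t.main} holds almost surely on the event that $V$ is $C^2$-small.

We call a function $V_k$ \emph{admissible} if $\|D^iV_k\|_\infty\leq\rho_k^{2-i+\alpha}$ for $i=0,1,2$. For large $k$ this fails with probability at most $\rho_k$. We write $V_{<k}$ and $V_{\geq k}$ for the head and the tail of \eqref{e.V}. An admissible tail satisfies $\|D^iV_{\geq k}\|_\infty\leq\rho_k^{2-i}$.

Until Section \ref{s.end} we fix a large level $k_*$, a small function $V_{<k_*}$, and a parameter $t$ with
\begin{equation}\label{e.t}
|t-t_{V_{<k_*}}|\leq C\rho_*^2.
\end{equation}
Here and below, a star stands for the index $k_*$. We call $V$ \emph{admissible} if it has this head and all the $V_k$, $k\geq k_*$, are admissible.

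There is a parallelogram $\cL$, of width $C\rho_*$ and vertical thickness $C\rho_*^2$, which contains the $\rho_*^2$-neighborhood of the tongue near $q$ for every admissible $V$. Its points are $C\rho_*^2$-close to both invariant manifolds.

\subsection{Chains and their Jacobi matrices}
A \emph{chain} consists of an admissible $V$ and a sequence of successive returns $z_j=(x_j,y_j)\in\cL$, $0\leq j\leq n+1$, with itineraries $w_0,\dots,w_n$. The indices $j$ are its \emph{sites}. The sites $0$ and $n+1$ are the \emph{boundary} sites, and the others are \emph{interior}. The \emph{distance} $N(i,j)$ is the sum of the lengths of the words between $i$ and $j$, and $N=N(0,n+1)$. Each word has length at least $s_*$.

At each interior site we have
\begin{equation}\label{e.orbit}
B_{w_{j-1}}(x_{j-1},x_j)-A_{w_j}(x_j,x_{j+1})=0.
\end{equation}
Let $H$ be the derivative of this system with respect to $x_1,\dots,x_n$. It is tridiagonal, and its entries are at most $C\rho_*$ by (R1) and (R2). In particular, its principal minors have modulus at most $1$.

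Let $J_j>0$ be the Jacobian from $z_0$ to $z_j$. Since $H_{j+1,j}/H_{j,j+1}=J_{j+1}/J_j$, the matrix
$$\cH=\mathrm{diag}(J_j^{-1/2})\,H\,\mathrm{diag}(J_j^{1/2})$$
is symmetric. Its off-diagonal entries have moduli $r_j=|\partial_2A_{w_j}\partial_1B_{w_j}|^{1/2}$. This formula defines $r_j$ for $0\leq j\leq n$, and
$$e^{-(1+c)N_{w_j}}\leq r_j\leq e^{-(1-c)N_{w_j}}.$$
We write $\cH_I$ for the principal submatrix on a set $I$.

\subsection{Active sites and edges}
For each chain we define decreasing sets $\cA_k$ of \emph{active} sites, starting with $\cA_{k_*}=\{1,\dots,n\}$. Let $G^k$ be the inverse of the submatrix of $\cH$ on the inactive interior sites, extended by zero. Let $S^k$ be the corresponding Schur complement, which is a tridiagonal matrix on $\cA_k$. Choose, by some fixed rule, a set $E\subset\cA_k$ which maximizes
$$|\det S^k_E|\;\widetilde\rho_{k+1}^{\;-|E|},$$
and put $\cA_{k+1}=\cA_k\setminus E$. We say that the sites of $E$ are \emph{eliminated at step $k$}. The empty set is a competitor, so $|\det S^k_E|\geq\widetilde\rho_{k+1}^{\;|E|}\geq\rho_k^{|E|}$.

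For $a\in\cA_k$, let $\varphi_a^k$ be the vector which equals $1$ at $a$, vanishes at the other active sites, and satisfies $\cH\varphi_a^k=0$ at the inactive sites. We extend it by zero to the boundary. Then
\begin{equation}\label{e.rec}
\varphi_a^{k+1}=\varphi_a^k+\sum_{b\in E}\varphi_a^{k+1}(b)\,\varphi_b^k,\qquad
G^{k+1}=G^k+\sum_{b,b'\in E}(S_E^k)^{-1}_{bb'}\,\varphi_b^k\otimes\varphi_{b'}^k.
\end{equation}

\begin{lemma}\label{l.maxvol}
For $a\in\cA_{k+1}$ and $b\in\cA_k$ we have $|\varphi_a^{k+1}(b)|\leq2$. The entries of $S^k$, $\varphi_a^k$ and $G^k$ are at most $2\widetilde\rho_k$, $4^k$ and $16^k/\widetilde\rho_k$ respectively.
\end{lemma}

\begin{proof}
Put $X=S^k/\widetilde\rho_{k+1}$ and $F=\cA_{k+1}$. The principal pivot transform
$$\begin{pmatrix}X_E^{-1}&-X_E^{-1}X_{EF}\\X_{FE}X_E^{-1}&X_F-X_{FE}X_E^{-1}X_{EF}\end{pmatrix}$$
has principal minors $\det X_{E\triangle I}/\det X_E$. By maximality, they have modulus at most $1$. This matrix is symmetric up to signs, so its minors of sizes one and two show that its entries are at most $2$. This bounds $(S_E^k)^{-1}$, $\varphi_a^{k+1}(b)$ and $S^{k+1}$. The rest follows by induction from \eqref{e.rec}, because at most two of the vectors $\varphi_b^k$ are non-zero at any site.
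\end{proof}

Let $k(a)\leq\infty$ be the last level at which $a$ is active. The \emph{loss} of the chain at level $k$ is
$$\Delta_k=\sum_{a=1}^ns_{\min\{k,k(a)\}}.$$
We have
\begin{equation}\label{e.det}
|\det(\cH+\mathrm i\rho_k)|\geq\rho_k^{|\cA_k|}\,|\det\cH_{\cA_k^c}|\geq e^{-\Delta_k}.
\end{equation}
The first inequality follows from Jacobi's formula for complementary minors and $\|(\cH+\mathrm i\rho_k)^{-1}\|\leq1/\rho_k$. The second is the product of the lower bounds on $|\det S_E^i|$, $i<k$.

A \emph{$k$-edge} $e$ is the part of the chain between two consecutive elements $a,b$ of $\cA_k\cup\{0,n+1\}$. We write $\cH_e$ and $H_e$ for the submatrices on its inner sites. Its \emph{coupling} is
$$\kappa(e)=\frac{\prod r_j}{|\det\cH_e|},$$
where the product is over the words of $e$. If both ends are interior, then $\kappa(e)=|S^k_{ab}|$.

Let $a$ be an interior end of $e$. The equations \eqref{e.orbit} at the inner sites determine the edge locally in terms of $x_a$ and $x_b$. We have
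$$P(e):=|\partial y_a/\partial x_b|=\kappa(e)(J_a/J_b)^{1/2}.$$
Put
\begin{equation}\label{e.xipsi}
\xi_j=(J_j/J_a)^{1/2}\varphi_a^k(j),\qquad\psi_j=(J_j/J_a)^{-1/2}\varphi_a^k(j).
\end{equation}
Then $\xi_j=\partial x_j/\partial x_a$, and $\psi$ solves the transposed equations. Note that $\psi_j\xi_j\geq0$.

Let $p_a^-$ and $p_a^+$ be the slopes $\partial y_a/\partial x_a$ along the $k$-edges before and after $a$. Then $S^k_{aa}=p_a^--p_a^+$. When a neighbor $b$ of $a$ is eliminated, the slope on that side changes by $\pm S^k_{ab}\varphi_a^{k+1}(b)$. This is at most twice the coupling.

\subsection{Cells, labels and codes}
The \emph{cell} of $a\in\cA_k$ is the triple
$$\sigma=(\bar x,\bar p,\bar y)\in\rho\mathbb Z\times\rho\mathbb Z\times\rho^2\mathbb Z$$
obtained by rounding $x_a$, $p_a^-$ and $y_a-\bar p(x_a-\bar x)$. It confines $z_a$ to a parallelogram of area $\rho^3$. There are at most $C\rho^{-4}$ cells at level $k$, and at most $C$ at level $k_*$. Boundary sites are given a formal cell $\partial$.

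Let $a\in\cA_{k+1}$. We say that step $k$ is \emph{quiet} at $a$ if $|S^k_{aa}|\leq\rho\lambda$ and both adjacent $k$-edges have coupling at most $\rho\lambda^3$. The first and last elements of $\cA_k$ are called \emph{extreme} at level $k$. A quiet step at a non-extreme site $a$ is
\begin{itemize}
\item \emph{free} if $|x_j-x_a|\geq\rho$ for every $j$ with $\varphi_a^k(j)\leq-\Theta^{-2}$;
\item \emph{pinned} if $|x_j-x_a|\leq\rho\lambda$ for some $j$ with $\varphi_a^k(j)\leq-\lambda$.
\end{itemize}
A step may be both, or neither.

The \emph{label} $\ell$ of $a\in\cA_k$ at step $k$ records three things: its cell $\sigma$ at level $k$; its cell $\sigma'$ at level $k+1$, or the fact that it is eliminated; and whether the step is free and whether it is pinned. A free or pinned label is called \emph{regular}. Boundary sites have the label $\partial$.

At any step the slope $p_a^-$ changes by at most $4\widetilde\rho$. So at most $\lambda^{-40}$ labels have a given $\sigma$, and at most $\lambda^{-40}$ have a given $\sigma'$. At a quiet step the slope changes by at most $\rho$. So at most $C$ regular labels have a given $\sigma'$.

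The \emph{code} of a $k_*$-edge consists of its word and its two cells. The code of a $(k+1)$-edge is the sequence
$$(\ell_0,e_1,\ell_1,\dots,e_m,\ell_m)$$
of the codes of the $k$-edges which compose it and of the labels of their ends. The \emph{$k$-code of a chain} is the list of the codes of its $k$-edges. It determines $N$ and $\Delta_k$.

Given $V_{<k}$, we say that an object of level $k$ \emph{occurs} if it arises from a chain for \emph{some} admissible $V$ with this head. Labels at step $k$ count as objects of level $k+1$. We only consider objects which occur. The resulting events are analytic, hence universally measurable.

\subsection{The main estimate}
Consider the following property of $V_{<k}$:
\begin{equation}\tag{$E_k$}
\sum_{k\text{-codes of chains}}e^{-\theta N+(1-c)\Delta_k}\leq\rho_k^{-300}.
\end{equation}

\begin{theorem}\label{t.est}
With probability at least $1-C\lambda_*^3$, the function $V$ is admissible and $(E_k)$ holds for all $k\geq k_*$.
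\end{theorem}

By \eqref{e.det}, property $(E_k)$ implies that every chain satisfies
\begin{equation}\label{e.loss}
\Delta_k\leq(1-9c)N+400s_k,\qquad\frac{r_0\cdots r_n}{|\det(\cH+\mathrm i\rho_k)|}\leq\rho_k^{-400}e^{-8cN}.
\end{equation}

\section{The geometry of edges}\label{s.geom}

In this section we fix $k$ and $V_{<k}$, and we assume $(E_i)$ for $k_*\leq i\leq k$. All functions $V$ are admissible and have the head $V_{<k}$.

\subsection{Edges are stable}

\begin{lemma}\label{l.decay}
If $N(i,j)\geq Ds$, then $|G^k_{ij}|$, $|\varphi_i^k(j)|$, and the coupling of a $k$-edge with ends $i,j$ are at most $\rho^7e^{-6cN(i,j)}$, whenever they are defined. Consequently, for every $k$-edge $e$ and every interior end of $e$,
\begin{equation}\label{e.norms}
\sum_j(|\xi_j|+|\psi_j|)\lesssim1,\qquad\|H_e^{-1}\|_{\ell^\infty\to\ell^\infty}\lesssim\lambda^{15}/\rho.
\end{equation}
\end{lemma}

\begin{proof}
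Write $G=G^k$. Let $i<j$ be inner sites of $e$ with $j-i\leq10s^2$, and let $I=[i,j]$. By Lemma \ref{l.maxvol}, $\rho\|G_I\|\leq1/|I|$. Hence
$$|\det(\cH_e+\mathrm i\rho1_I)|=|\det\cH_e|\,|\det(1+\mathrm i\rho G_I)|\leq2|\det\cH_e|.$$
Taking imaginary parts shows that the compression of $(\cH_e+\mathrm i\rho1_I)^{-1}$ to $\{i,j\}$ has norm at most $1/\rho$. Let $D_-$ and $D_+$ be the determinants of the parts of $\cH_e$ before $i$ and after $j$. Jacobi's formula gives
$$|\det(\cH_e+\mathrm i\rho1_I)|\geq\rho^2\,|D_-D_+|\,|\det(\cH_{(i,j)}+\mathrm i\rho)|.$$
Also $|G_{ij}|=r_i\cdots r_{j-1}|D_-D_+/\det\cH_e|$. Applying \eqref{e.loss} to the chain $z_i,\dots,z_j$, we get
$$|G_{ij}|\leq2\rho^{-402}e^{-8cN(i,j)}.$$
In particular, $|G_{ij}|\leq\frac12e^{-7cN(i,j)}$ if $s^2\leq j-i\leq10s^2$. This last bound extends to all $j-i\geq s^2$ by induction, using the Wronskian identity
$$|G_{ij}|=r_l\,|G_{il}G_{l+1,j}-G_{i,l+1}G_{lj}|$$
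with $l$ halfway between $i$ and $j$.

For $j>a$ we have $|\varphi^k_a(j)|=r_a|G_{a+1,j}|$, and an edge from $a$ to $b>a$ has coupling $r_{b-1}|\varphi^k_a(b-1)|$. The other direction is symmetric. So all three quantities are at most $\rho^{-403}e^{-7cN(i,j)}$, which gives the first claim.

By (R3), passing from $\cH$ to $H$ costs a factor $e^{\alpha N(i,j)}$. Beyond distance $Ds$, the decay absorbs this factor. Within distance $Ds$ it is at most $\Theta^{1/10}$, there are at most $2Ds$ sites, and Lemma \ref{l.maxvol} applies. This proves \eqref{e.norms}.
\end{proof}

\begin{lemma}\label{l.bvp}
Let $e$ be a $k$-edge with ends $a,b$. Change the tail $V_{\geq k}$, and move $x_a$ and $x_b$ by $\tau,\tau'\lesssim\rho\lambda^{-3}$. (Boundary sites are not moved.)
\begin{itemize}
\item[(i)] The equations at the inner sites have a unique solution within $\rho\lambda^{-4}$ of $e$. Up to $O(\rho\lambda^9)$, its displacement is the linear response to $\tau$ and $\tau'$. The vector $\xi$ changes by $O(\lambda^{12})$.
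\item[(ii)] If $\kappa(e)\leq\rho\lambda^3$, then $P\lesssim\rho\lambda^3$ for the perturbed edge.
\item[(iii)] Suppose that two $k$-edges have the same code, and the same $x$-coordinate at any end which is a boundary site. Then their $x$-coordinates differ by at most $\rho\lambda^{-1}$ at every site.
\end{itemize}
\end{lemma}

\begin{proof}
The equations are uniformly $C^2$ in $\ell^\infty$. Changing the tail changes them by $O(\rho^2)$, and their derivatives by $O(\rho)$. So (i) follows from \eqref{e.norms} and the contraction principle.

Let $m$ be the number of words of $e$. By \eqref{e.dist} and \eqref{e.norms}, the product of the off-diagonal entries and $\det H_e$ change by factors at most $\exp(m\lambda^{10})$. This is bounded if $N(a,b)\leq Ds$. Otherwise it is absorbed by the decay in Lemma \ref{l.decay}. This proves (ii).

We prove (iii) by induction on $k$. The constituent edges differ by at most $\rho_{k-1}\lambda_{k-1}^{-1}\leq\rho\lambda^{-2}$, and the ends differ by at most $\rho$. So the second edge is the solution given by (i), whose displacement is $O(\rho)$.
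\end{proof}

Let $a$ be an interior end of a $k$-edge. The \emph{core} of the edge at $a$ is the set of sites from $a$ to the farthest site $m$ of the edge with $|\varphi_a^k(m)|\geq\lambda^6$. It lies within distance $Ds$ of $a$.

Let $\Xi_j$ and $\Upsilon_j$ be the images at $z_j$, under the derivative of $g$, of the vectors $(1,p_a^\pm)$ and $(0,1)$ at $z_a$. The sign is that of the side of the edge. The first coordinate of $\Xi_j$ is $\xi_j$. For $j\neq a$ in the core, the first coordinate of $\Upsilon_j$ is $\pm(H_e^{-1})_{jm}/\psi_m$. Indeed, a unit forcing at $m$ fixes $x_a$ and moves $y_a$ by $\pm\psi_m$. So, on the core,
\begin{equation}\label{e.frame}
\|\Xi_j\|\lesssim1,\qquad\|\Upsilon_j\|\lesssim\lambda^9/\rho,\qquad\det(\Xi_j,\Upsilon_j)^{\pm1}\lesssim1.
\end{equation}
In the next lemma, vectors at $z_j$ are written in the basis $(\Xi_j,\Upsilon_j)$.

\begin{lemma}\label{l.ivp}
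Let $i$ be a site of the core, and let $z_i'=z_i+(\tau,\upsilon)$ with $\tau\lesssim\rho$ and $\upsilon\lesssim\rho^2$. For any tail $V_{\geq k}$, the orbit of $z_i'$ follows the same words along the whole core, and
$$z_j'-z_j=\big(\tau+O(\rho\lambda^9),\,O(\rho^2)\big).$$
Moreover, a tangent vector $(\dot\tau,\dot\upsilon)$ at $z_i'$ with $\dot\tau\lesssim1$ and $\dot\upsilon\lesssim\rho$ is carried to $(\dot\tau+O(\lambda^9),O(\rho))$ at $z_j'$.
\end{lemma}

\begin{proof}
In these bases the linearized dynamics is the identity. By \eqref{e.frame}, a vertical vector of size $\delta$ has coordinates $(O(\delta\lambda^9/\rho),O(\delta))$.

Suppose that the $x$-displacements are $O(\rho)$. Then the relations $y=A_w$ and $y'=B_w$ differ from their linearizations by vertical errors $O(\rho^2)$. For tangent vectors whose first coordinates are $O(1)$, the vertical errors are $O(\rho)$. There are $O(1)$ sites, so summing the errors gives both formulas.

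In turn, the formulas show that the $x$-displacements are $\tau\xi_j+O(\rho\lambda^9)$, and that the first coordinates of the tangent vectors are $\dot\tau\xi_j+O(\lambda^9)$. So the assumed bounds persist along a continuous deformation of the initial data and of the tail. In particular, the orbit stays in the domains of the same words.
\end{proof}

Suppose that $b$ is eliminated at step $k-1$, that $a\in\cA_k$, and that $|\varphi_a^k(b)|\geq\lambda_{k-1}$. We then say that there is a \emph{transfer} from the cell of $b$ at level $k-1$ to the cell of $a$ at level $k$.

\begin{lemma}\label{l.transfer}
From a given cell there are transfers to at most $\lambda^{-C}$ cells.
\end{lemma}

\begin{proof}
The site $b$ lies in a core at $a$. Let $\pi$ be the slope of $\Xi_b$, and let $b^-$ be the site preceding $b$ at level $k-1$. The slope $\pi$ differs from the slope $p_b^-$ of level $k-1$ by $S^{k-1}_{bb^-}\varphi_a^k(b^-)/\varphi_a^k(b)$, or by zero if $b^-$ is a boundary site. This is at most $\rho\lambda^{-18}$.

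Record the integer $a-b$. Round $x_b$ to $\bar x\in\rho\lambda\mathbb Z$, round $\pi$ to $\bar\pi\in\rho\mathbb Z$, and round $y_b-\bar\pi(x_b-\bar x)$ to $\rho^2\mathbb Z$. Given the cell of $b$, these data take at most $\lambda^{-C}$ values.

If two chains have the same data, then Lemma \ref{l.ivp} applies at $b$, because $1/\xi_b\lesssim\lambda^{-1}$. So at $a$ their $x$-coordinates differ by $O(\rho)$, their slopes on the side of $b$ differ by $O(\rho)$, and their heights above the tangent line differ by $O(\rho^2)$. Since $|p_a^--p_a^+|\leq2\widetilde\rho$, at most $\lambda^{-40}$ cells remain possible for $a$.
\end{proof}

\subsection{A normal form at quiet steps}
The next result says that all the futures which leave a cell at a quiet step are nearly parallel, and that they respond to $V_k$ in the same way. The same holds for the pasts.

\begin{proposition}\label{p.normal}
Let $\sigma=(\bar x,\bar p,\bar y)$ be a cell of level $k$. There are functions $F_0^\pm$, numbers $\varphi_j,\xi_j,\psi_j$, and affine maps $\zeta_j:\mathbb R\to\mathbb R^2$, for $-m^-\leq j\leq m^+$ with $m^\pm\leq Ds$, which depend only on $\sigma$ and $V_{<k}$ and have the following properties.

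The numbers $\varphi_j,\xi_j,\psi_j$ have the same sign, equal $1$ for $j=0$, and satisfy $|\psi_j|\leq\Theta^{1/10}|\varphi_j|$. The first coordinate $X_j$ of $\zeta_j$ has slope $\xi_j$, and $X_0(x)=x$. Put
$$F^-=F_0^-+\sum_{j\leq0}\psi_j\,V_k\circ\zeta_j,\qquad F^+=F_0^+-\sum_{j>0}\psi_j\,V_k\circ\zeta_j.$$
Then every quiet step from $\sigma$ to a cell $(\bar x',\bar p',\bar y')$ satisfies, for both signs,
\begin{equation}\label{e.normal}
\bar p'=(F^\pm)'(\bar x')+O(\rho\lambda),\qquad\bar y'=F^\pm(\bar x')+h^\pm+O(\rho^2\lambda^2),
\end{equation}
with $h^\pm\lesssim\rho^2$. If the site is not extreme, then $h^\pm$ depends only on $V_{<k}$ and on the code of the $k$-edge on that side. Moreover:
\begin{itemize}
\item[(F)] if the step is free, then $|X_j(\bar x')-\bar x'|\geq\rho/2$ whenever $\varphi_j\leq-2\Theta^{-2}$;
\item[(P)] if the step is pinned, then $\bar x'$ lies in a set of $O(1)$ points which depends only on $\sigma$ and $V_{<k}$.
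\end{itemize}
\end{proposition}

\begin{proof}
We treat the side $+$, the other side being symmetric. Consider all chains, for all tails, with a site whose cell is $\sigma$ and at which step $k$ is quiet. Give this site the number $0$. Choose a \emph{reference} chain whose core $[0,m]$ on this side is longest. Put $m^+=m$, and take $\varphi_j,\xi_j,\psi_j$ from the reference chain.

\smallskip
\emph{Step 1: the cores agree.} Lemma \ref{l.ivp} applies at site $0$ to any other of these chains, because the cells are equal and the slopes $p_0^+$ are within $2\rho$ of $\bar p$. So its orbit follows the reference words up to site $m$.

Its edge cannot end at a site $j\leq m$. Indeed, $|\partial x_j/\partial y_0|$ would then equal $1/P$ with $P\lesssim\rho\lambda^3$, whereas Lemma \ref{l.ivp} bounds this derivative by $O(\lambda^9/\rho)$.

Hence on $[0,m]$ its vectors $\Xi_j$ equal the reference ones up to $O(\lambda^9)$. By \eqref{e.dist} and \eqref{e.xipsi}, so do its numbers $\varphi_j,\xi_j,\psi_j$. Beyond $m$, every chain has $\sum(|\xi_j|+|\psi_j|)\lesssim\lambda^6$.

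\smallskip
\emph{Step 2: the curves are nearly parallel.} For each chain, replace $V$ by $V_{<k}$, fix the $x$-coordinate of the far end, and let $x_0=x$ vary in the interval $|x-\bar x|\leq\rho\lambda^{-3}$. Lemma \ref{l.bvp} gives a curve $y_0=Y(x)$ with $Y(\bar x)=\bar y+O(\rho^2)$. Let $F_0^+$ be the curve of the reference chain, and let $h=Y-F_0^+$. We claim that
\begin{equation}\label{e.parallel}
h'\lesssim\rho\lambda^3\quad\text{on the whole interval.}
\end{equation}

Let $M(x)$ be the Jacobi matrix on site $0$ and the inner sites, where row $0$ is the derivative of $-A_{w_0}$. Then $M\xi$ and $\psi^TM$ equal $-Y'$ at site $0$ and vanish elsewhere. Hence
\begin{equation}\label{e.incr}
Y'(x)-Y'(\bar x)=-\sum_{i,j}\psi_i(\bar x)\,\big(M_{ij}(x)-M_{ij}(\bar x)\big)\,\xi_j(x).
\end{equation}
The differences of entries are $O(\rho\lambda^{-3})$. So the terms with $i>m$ or $j>m$ contribute $O(\rho\lambda^3)$.

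For $i,j\leq m$, we compare the chain with the reference chain. The coefficients $\psi_i\xi_j$ agree up to $O(\lambda^9)$. By Lemmas \ref{l.bvp} and \ref{l.ivp}, the points of the two cores agree up to $O(\rho\lambda^6)$ for each $x$. So the entries $M_{ij}(x)$ agree up to $O(\rho\lambda^6)$. For $M_{mm}$ this uses (R1), since the words following site $m$ may differ. We conclude that $h'(x)-h'(\bar x)\lesssim\rho\lambda^3$.

If $h$ has no zero in the interval, then \eqref{e.parallel} follows, since $h(\bar x)\lesssim\rho^2$. At a zero of $h$, the two edges are pieces of the same orbit. Look at the far end of the shorter edge. There the images of the two tangent vectors $(1,Y')$ and $(1,(F_0^+)')$ have first coordinates $0$ and $O(1)$, in some order. These coordinates differ by $|h'|/P$. So $h'\lesssim P\lesssim\rho\lambda^3$ at this zero, by Lemma \ref{l.bvp}(ii). This proves \eqref{e.parallel}.

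Put $h^+=h(\bar x)$. Two edges with interior ends and the same code lie in the same family of solutions, by Lemma \ref{l.bvp}(iii). Their far ends differ by at most $\rho$. By Lemma \ref{l.bvp}(ii), their values of $h^+$ differ by $O(\rho^2\lambda^3)$. So we may fix one value of $h^+$ for each such code.

\smallskip
\emph{Step 3: the tail is restored.} Equation \eqref{e.orbit} at site $j$ now acquires the term $V_{\geq k}(\widehat z_j)$, where $\widehat z_j=T_V^{-1}(z_j)$. By \eqref{e.norms}, the inner sites move by $O(\rho\lambda^{15})$. Pairing the equations with $\psi$, and using \eqref{e.incr} for the slope, we get
\begin{align*}
y_0&=Y(x_0)-\sum_{j>0}\psi_jV_{\geq k}(\widehat z_j)+O(\rho^2\lambda^9),\\
p_0^+&=Y'(x_0)-\sum_{j>0}\psi_j\,DV_{\geq k}(\widehat z_j)\,\frac{\partial\widehat z_j}{\partial x_0}+O(\rho\lambda^9).
\end{align*}
On the side $-$ the signs are opposite, and site $0$ contributes as well.

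Let $\zeta_j$ be the affine approximation at $\bar x$ of the point $\widehat z_j$ along the reference curve of Step 2. For $j\leq m$ we have $\widehat z_j=\zeta_j(x_0)+O(\rho\lambda^9)$, and the derivatives agree up to $O(\lambda^9)$. We drop the sites $j>m$ and the function $V_{\geq k+1}$. This costs $O(\rho^2\lambda^2)$ in the first formula and $O(\rho\lambda)$ in the second.

Finally, $(F^\pm)'$ has Lipschitz constant $O(1)$. At a quiet step $|p_0^--p_0^+|\leq\rho\lambda$, and $p_0^-$ changes by at most $2\rho\lambda^3$. Rounding therefore gives \eqref{e.normal}.

For each chain and each site of the reference core, $x_j=X_j(\bar x')+O(\rho\lambda)$. With Step 1, this gives (F). At a pinned step we get $X_j(\bar x')-\bar x'\lesssim\rho\lambda$ for some $j$ with $\xi_j<0$. The function $X_j(x)-x$ then has slope less than $-1$, and $\bar x'\in\rho\lambda\mathbb Z$. This gives (P).
\end{proof}

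\section{The main estimate holds with high probability}\label{s.prob}

\subsection{One random step}
We keep the assumptions of Section \ref{s.geom}, and let $V_k$ be random. Fix a cell $\sigma$ and put
$$\Phi=F^--F^+=F_0^--F_0^++\sum_j\psi_j\,V_k\circ\zeta_j.$$
A \emph{grid point} is a point $x\in\rho\lambda\mathbb Z$ with $|x-\bar x|\leq\rho$. It is \emph{critical} if $\Phi'(x)\lesssim\rho\lambda$, with the constant that \eqref{e.normal} provides for $\bar x'$.

\begin{lemma}\label{l.gauss}
\begin{itemize}
\item[(i)] A given grid point is critical with probability $O(\lambda)$.
\item[(ii)] Let $h\in\mathbb R$, and let $x$ be a grid point which satisfies the conclusion of \textup{(F)}. The probability that $x$ is critical and $\Phi(x)-h\lesssim\rho^2\lambda^2$ is $O(\lambda^3)$.
\item[(iii)] With probability at least $1-\rho^6$, at most $\lambda^{-\nu/2}$ grid points are critical.
\end{itemize}
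\end{lemma}

\begin{proof}
We use the following property of Gaussian measures. If a Cameron--Martin function $v$ is annihilated by some linear functionals, then the conditional standard deviation of another functional $L$, given those, is at least $|L(v)|/\|v\|$.

Let $x$ be a grid point and $\rho\lambda\leq\delta\leq\rho$. There are only $O(1)$ points $\zeta_j(x)$, so some annulus around $\zeta_0(x)$ of radius comparable to $\delta$ and width at least $\delta/\Theta$ avoids them all. Hence there is a cutoff $\omega$ with the following properties. It is supported in the disc of radius $\delta/4$ around $\zeta_0(x)$. It equals $1$ near $\zeta_0(x)$, and it is identically $0$ or identically $1$ near each $\zeta_j(x)$. It satisfies $D^i\omega\lesssim\delta^{-i}$ for $i\leq4$.

Denote the first coordinate of the plane by $X$, and put
$$v_1=\delta\,(X-x)\,\omega,\qquad v_2=\delta^2\omega.$$
By scaling, their Cameron--Martin norms for $V_k$ are $O(\delta^{-2\alpha})=O(1)$.

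Adding $v_1$ to $V_k$ increases $\Phi'(x)$ by
$$\delta\sum_j\psi_j\xi_j\,\omega(\zeta_j(x))\geq\delta,$$
because no term is negative. Taking $\delta=\rho$ proves (i).

Adding $v_2$ does not change $\Phi'(x)$, and it changes $\Phi(x)$ by $\delta^2\sum_j\psi_j\,\omega(\zeta_j(x))$. Take $\delta=\rho$ and assume (F). The negative terms of the sum have total size at most $2Ds\cdot2\Theta^{-2+1/10}\leq1/2$. So $\Phi(x)$ increases by at least $\rho^2/2$. This proves (ii).

For (iii), take grid points $x^1,\dots,x^p$. Let $\delta_i$ be the smaller of $\rho$ and the distance from $x^i$ to the set of all $X_j(x^{i'})$ with $i'<i$. If $\delta_i\geq\rho\lambda$, the function $v_1$ for $x^i$ and $\delta_i$ does not affect $\Phi'(x^{i'})$ for $i'<i$. So, given these values, $x^i$ is critical with probability $O(\min\{1,\rho\lambda/\delta_i\})$. The sum of this bound over $x^i$ is at most $p\Theta^C$. Hence the $p$-th moment of the number of critical points is at most $(p\Theta^C)^p$. Markov's inequality, with a large fixed $p$, gives (iii).
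\end{proof}

\subsection{Forward and backward weights}
We define positive weights $u_k^\pm(e)$ on the codes of $k$-edges. They depend only on $V_{<k}$, and for every cell $\sigma$, including $\partial$, they satisfy
\begin{equation}\label{e.kraft}
\sum_{e\text{ starts at }\sigma}u_k^+(e)\leq1,\qquad\sum_{e\text{ ends at }\sigma}u_k^-(e)\leq1.
\end{equation}
At level $k_*$ we take $u^\pm(e)=e^{-\theta N_w}/\rho_*$, where $w$ is the word of $e$. Then \eqref{e.kraft} follows from (R2), since $2\theta>1$.

Suppose that $u_k^\pm$ are defined, that $(E_i)$ holds for $i\leq k$, and that $V_k$ is admissible. For a regular label $\ell$ at step $k$, let $u^+(\ell)$ be the total $u_k^+$-weight of the codes which occur just after $\ell$. Let $u^-(\ell)$ be the total $u_k^-$-weight of the codes which occur just before $\ell$. For the other labels put $u^\pm(\ell)=1$. Put also
$$\gamma(\ell)=\lambda^\nu\ \text{ if $\ell$ is regular},\qquad\gamma(\partial)=1,\qquad\gamma(\ell)=\lambda^{41}\ \text{ otherwise}.$$
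For a code $e=(\ell_0,e_1,\dots,e_m,\ell_m)$ we define
\begin{align*}
u_{k+1}^+(e)&=\frac1{u^+(\ell_0)}\prod_{i=0}^m\gamma(\ell_i)\prod_{i=1}^mu_k^+(e_i),\\
u_{k+1}^-(e)&=\frac1{u^-(\ell_m)}\prod_{i=0}^m\gamma(\ell_i)\prod_{i=1}^mu_k^-(e_i).
\end{align*}

These weights satisfy \eqref{e.kraft} under the following condition:
\begin{itemize}
\item[$(Q_k)$] from each cell of level $k$, the quiet steps lead to at most $\lambda^{-\nu/2}$ values of $\bar x'$.
\end{itemize}
Indeed, by $(Q_k)$ and \eqref{e.normal}, only $O(\lambda^{-\nu/2})$ regular labels occur at a given end of a given $k$-code. So the sum of $\gamma$ over all labels at that end is at most $1$. The sum of $\gamma$ over the labels with a given new cell is also at most $1$.

Now run the following process from a cell of level $k+1$. Choose $\ell_0$ with probability $\gamma(\ell_0)$. Choose $e_1$ with probability $u_k^+(e_1)/u^+(\ell_0)$, and then $\ell_1$ with probability $\gamma(\ell_1)$. If $\ell_1$ is an elimination, choose $e_2$ with probability $u_k^+(e_2)$, and continue. The probability of obtaining $e$ is $u_{k+1}^+(e)$. This proves \eqref{e.kraft} for $u^+_{k+1}$, and $u^-_{k+1}$ is symmetric.

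Let $U_k^\pm$ be the product of the weights $u_k^\pm$ of the edges of a chain. By \eqref{e.kraft}, the sum of $U_k^\pm$ over all $k$-codes of chains is at most $1$. By Cauchy--Schwarz,
\begin{equation}\label{e.CS}
\sum_{k\text{-codes of chains}}(U_k^+U_k^-)^{1/2}\leq1.
\end{equation}
Let $\ell_{a,i}$ be the label of the site $a$ at step $i$. The definitions give
\begin{equation}\label{e.product}
U_k^+U_k^-\geq e^{-2\theta N+2ns_*}\prod_{k_*\leq i<k}\ \prod_{a\in\cA_i}\frac{\gamma(\ell_{a,i})^4}{u^+(\ell_{a,i})\,u^-(\ell_{a,i})}.
\end{equation}

\subsection{Lineages}
We now show that the denominators in \eqref{e.product} are usually small. A \emph{move} at step $k$ goes from a cell of level $k$ to a cell of level $k+1$, and it carries a weight. There are four kinds.
\begin{itemize}
\item Every label with a new cell gives a \emph{plain} move, of weight $\lambda^{41}$.
\item Every free label $\ell$ gives a \emph{free} move, of weight $u^+(\ell)u^-(\ell)\lambda^{-2+2\nu}$.
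\item Every pinned label $\ell$ gives two \emph{pinned} moves, of weights $u^+(\ell)\lambda^{-1+\nu}$ and $u^-(\ell)\lambda^{-1+\nu}$.
\item Every transfer is a move. Its weight is $1/(2m)$, where $m$ is the number of transfers from the same cell.
\end{itemize}
A \emph{lineage} is a sequence of consecutive moves starting from a cell of level $k_*$. Its weight is the product of the weights of its moves. Let $Z_k$ be the total weight of the lineages which end at level $k$. Then $Z_{k_*}\leq C$.

\begin{lemma}\label{l.mart}
Suppose that $u_k^\pm$ are defined and that $(E_i)$ holds for $i\leq k$. Put $Z_{k+1}=0$ if $V_k$ is not admissible. Then the conditional expectation of $Z_{k+1}$, given $V_{<k}$, is at most $Z_k$.
\end{lemma}

\begin{proof}
Fix a cell $\sigma$, a code $e^-$ ending at $\sigma$, and a code $e^+$ starting at $\sigma$. Suppose that $e^-$ occurs before a free label $\ell$ and that $e^+$ occurs after it. By \eqref{e.normal}, the point $\bar x'$ is critical and
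$$\Phi(\bar x')+h^--h^+\lesssim\rho^2\lambda^2.$$
Moreover $\bar x'$ determines $\ell$ up to $O(1)$ choices. There are $O(\lambda^{-1})$ grid points. By Lemma \ref{l.gauss}(ii), the expected number of such labels is $O(\lambda^2)$. Summing over $e^\pm$ and using \eqref{e.kraft}, we get
$$\mathbb E\sum_{\ell\text{ free, from }\sigma}u^+(\ell)u^-(\ell)\lesssim\lambda^2.$$
In the same way, (P) and Lemma \ref{l.gauss}(i) give, for each sign,
$$\mathbb E\sum_{\ell\text{ pinned, from }\sigma}u^\pm(\ell)\lesssim\lambda.$$
So the expected total weight of the moves from $\sigma$ is at most $\lambda+O(\lambda^\nu)+\frac12\leq1$.
\end{proof}

\subsection{Most steps are quiet}
We measure step $i$ by its \emph{duration} $\eta s_i=\log(1/\lambda_i)=s_{i+1}-s_i$.

\begin{lemma}\label{l.quiet}
Assume $(E_i)$ for $i<l$. Let $a\in\cA_l$ be either non-extreme at level $l$, or at distance at least $Ds_l$ from both boundary sites. Let $l_0\geq k_*$ be the first level with $s_{l_0}\geq\sqrt\eta\,s_l$.

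Then at most $4D/\sqrt\eta$ other sites of $\cA_{l_0}$ lie within distance $Ds_l$ of $a$. Moreover, the steps $i\leq l$ which lie outside $[l_0,l-60]$, or which are not quiet at $a$, have total duration at most $300D\sqrt\eta\,s_l$.
\end{lemma}

\begin{proof}
An $l_0$-edge with interior ends has $\prod r_j\leq\kappa(e)\leq2\widetilde\rho_{l_0}$. So its length is at least $s_{l_0}/2$. This gives the first claim.

Let $i\in[l_0,l-60]$, and suppose that none of these nearby sites is eliminated at the steps $i,\dots,i+59$. Suppose that an edge adjacent to $a$ at a level $i'\in[i,i+29]$ has coupling larger than $\rho_{i'}\lambda_{i'}^3$. By Lemma \ref{l.decay}, its other end is one of the nearby sites. So it is still an edge at level $i'+30$, and its coupling is at most $2\widetilde\rho_{i'+30}<\rho_{i'}\lambda_{i'}^3$. This is a contradiction.

Hence all these couplings are small, and
$$|S^i_{aa}|\leq2\widetilde\rho_{i+30}+120\rho_i\lambda_i^3\leq\rho_i\lambda_i.$$
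So step $i$ is quiet. The remaining steps have total duration at most
$$2\sqrt\eta\,s_l+\big(61+240D/\sqrt\eta\big)\eta s_l\leq300D\sqrt\eta\,s_l.\qedhere$$
\end{proof}

\subsection{Closing the induction}
We say that $V$ is \emph{good at level $k$} if $V_i$ is admissible and $(Q_i)$ holds for $k_*\leq i<k$, and if $Z_i\leq\lambda_i^{-3}$ for $k_*\leq i\leq k$. The next proposition shows inductively that all the objects in this definition make sense.

\begin{proposition}\label{p.close}
If $V$ is good at level $k$, then $(E_k)$ holds.
\end{proposition}

\begin{proof}
By induction, $(E_i)$ holds for $i<k$. By \eqref{e.CS}, it suffices to show that every chain satisfies
\begin{equation}\label{e.goal}
\log(U_k^+U_k^-)\geq-2\theta N+(2-2c)\Delta_k-600s_k.
\end{equation}
For $k=k_*$ this follows from \eqref{e.product}. In general, we fix a chain and distribute most of the factors $u^\pm(\ell_{a,i})$ among a small number of lineages.

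For a site $a$, let $l=l(a)\leq k$ be the last level at which $a$ is active and not extreme, and let $l_0$ be as in Lemma \ref{l.quiet}. A site which is extreme from the start has no such level. It will only make plain moves.

\smallskip
\emph{Step 1: pinned intervals.} Let $i\in[l_0,l-60]$ be a step which is quiet but not free at $a$. There is a site $j$ with $\varphi_a^i(j)\leq-\Theta_i^{-2}$ and $|x_j-x_a|<\rho_i$. Let $m\in[l_0,i]$ be the smallest level such that
$$\varphi_a^h(j)\leq-\frac hi\,\Theta_i^{-2}\quad\text{for all }h\in[m,i].$$
For $h\geq l_0$ we have $s_h\geq\sqrt\eta\,s_i$, and so $\lambda_h\leq\Theta_i^{-3}$. Hence every quiet step in $[m,i)$ is pinned.

If $m>l_0$, then $\varphi_a^m(j)-\varphi_a^{m-1}(j)\leq-\Theta_i^{-2}/i$. By \eqref{e.rec} and Lemma \ref{l.maxvol}, some site $b$ eliminated at step $m-1$ satisfies
\begin{equation}\label{e.donor}
|\varphi_a^m(b)|\geq\frac{\Theta_i^{-2}}{2i\,4^m}\geq\lambda_{m-1}.
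\end{equation}
So there is a transfer from $b$ to $a$. By Lemma \ref{l.decay}, $b$ lies within distance $Ds_l$ of $a$.

Merge the intervals $[m,i]$ which intersect, and call the results the \emph{pinned intervals} of $a$. In a pinned interval, every quiet step except possibly the last one is pinned. Outside the pinned intervals, every quiet step of $[l_0,l-60]$ is free. For each pinned interval which begins at a level $m>l_0$, choose a site $b$ as in \eqref{e.donor} and call it the \emph{donor}. By Lemma \ref{l.quiet}, the site $a$ has at most $1+4D/\sqrt\eta$ pinned intervals.

\smallskip
\emph{Step 2: no site is a donor twice.} A site $b$ eliminated at step $m-1$ can only be the donor of an interval which begins at $m$. This interval must belong to one of the ends $a,a'$ of the $m$-edge $e$ containing $b$.

Suppose that $b$ serves both ends. Then $a$ and $a'$ are active at level $m+60$, so $\kappa(e)\leq2\widetilde\rho_{m+60}$. On the other hand, Cramer's rule gives
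$$|\varphi_a^m(b)\,\varphi_{a'}^m(b)|=\kappa(e)\,|G^m_{bb}|.$$
So $\kappa(e)\geq\lambda_{m-1}^2\,\widetilde\rho_m/16^m$, which is a contradiction.

\smallskip
\emph{Step 3: the lineages.} Call a step of $a$ \emph{useful} if it is quiet, lies in $[l_0,l-60]$, and is not the last step of a pinned interval. Call the other steps of $a$ \emph{lost}.

The \emph{main} lineage of $a$ follows the cells of $a$ from level $k_*$ to level $\min\{k,k(a)\}$. It makes the plain move at lost steps. At useful steps it makes the free move outside the pinned intervals, and the pinned move with sign $-$ inside them.

Each pinned interval carries a \emph{second} lineage, which follows the cells of $a$ to the end of the interval. It makes the pinned move with sign $+$ at useful steps, and the plain move at lost steps. If the interval begins at $l_0$, this lineage reaches it by plain moves along the cells of $a$. Otherwise it is the main lineage of the donor, prolonged by the transfer.

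By Step 2, each main lineage is prolonged at most once. So we obtain a family of lineages in which each useful step contributes exactly the factor $u^+u^-\lambda^{-2+2\nu}$. Each lost step contributes at most two plain moves. A lineage which ends at level $i$ has weight at most $Z_i\leq\lambda_i^{-3}$. We multiply these inequalities and use Lemma \ref{l.transfer}. This gives
\begin{equation}\label{e.lineages}
\prod_{\text{useful}}u^+u^-\lambda^{-2+2\nu}\leq\prod_{\text{lost}}\lambda^{-82}\prod_{\text{transfers}}\lambda^{-C}\prod_{\text{ends}}\lambda^{-3}.
\end{equation}

\smallskip
\emph{Step 4: the balance.} Insert \eqref{e.lineages} into \eqref{e.product}, and use $u^\pm\leq1$ at the lost steps. A useful step adds $2-6\nu=2-c$ times its duration to $\log(U_k^+U_k^-)$. A lost step falls short of this by at most $250$ times its duration. For each site $a$, the number $s_*$ and the durations of the steps of $a$ add up to at least $s_{\min\{k,k(a)\}}$. Hence
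$$\log(U_k^+U_k^-)\geq-2\theta N+(2-c)\Delta_k-\mathcal E,$$
where $\mathcal E$ is the total cost of the lost steps, the transfers and the ends.

By Lemma \ref{l.quiet} and Step 1, the costs incurred by $a$ up to level $l(a)$ are at most an absolute constant times $D\sqrt\eta\,s_{l(a)}$. For small $\eta$, their sum over $a$ is at most $c\Delta_k$. All other costs are incurred at extreme sites, and there are at most two of these at each level. So the other costs total at most $2\cdot253\sum_{i\leq k}\eta s_i\leq600s_k$. This proves \eqref{e.goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.est}]
Every $V$ is good at level $k_*$. Consider the event that $V$ is good at level $k$ but not at level $k+1$. By Proposition \ref{p.close}, Section \ref{s.geom} applies at level $k$.

Admissibility of $V_k$ fails with probability at most $\rho_k$. By Lemma \ref{l.gauss}(iii), summed over the cells, $(Q_k)$ fails with probability at most $\rho_k$. By Lemma \ref{l.mart} and induction, the integral of $Z_{k+1}$ over the event that $V$ is good at level $k$ is at most $C$. So the bound on $Z_{k+1}$ fails with probability at most $C\lambda_{k+1}^3$.

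Summing over $k\geq k_*$, we find that $V$ is good at all levels with probability at least $1-C\lambda_*^3$.
\end{proof}

\section{The stable set has Hausdorff dimension $<2$}\label{s.end}

In the next two propositions we assume that $t>t_V$ and that $V$ is good at all levels. We denote by $\chi_1>0$ a constant, depending only on $f_0$, such that a piece of orbit with $T$ iterates has length at least $\chi_1T$ when $T$ is large.

\begin{proposition}\label{p.exp}
Every ergodic measure on $\Lambda_g$ has one exponent $\geq c\chi_1$ and one exponent $\leq-c\chi_1$.
\end{proposition}

\begin{proof}
This is clear for measures carried by the horseshoe. Any other ergodic measure charges $\cL$. Consider the induced probability on $\cL$. By Kac's formula, the length of a return has a finite mean $\overline N$.

Let $L(z)$ be the Lyapunov exponent of the transfer matrices of $\cH-z$, namely
$$\frac1{\cH_{j,j+1}}\begin{pmatrix}z-\cH_{jj}&-1\\ r_j^2&0\end{pmatrix}\in SL(2,\mathbb C).$$
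The upper left entry of the product of $n$ such matrices has modulus $|\det(\cH-z)|/(r_1\cdots r_n)$. So \eqref{e.loss} gives $L(\mathrm i\rho_k)\geq8c\overline N$ for every $k$. The function $L$ is an infimum of continuous functions, so it is upper semicontinuous. Hence $L(0)\geq8c\overline N$.

In the coordinates $(\delta x_j,\ \delta y_j-\partial_2B\,\delta x_j)$, the derivative of a return is the transfer matrix at $z=0$ multiplied by the square root of the Jacobian. By (R3), the exponents of the induced map are therefore within $\alpha\overline N$ of $\pm L(0)$. It remains to divide by the mean return time.
\end{proof}

Let $\mathcal N$ be the $\delta$-neighborhood of $\widehat R$. We take $\delta$ so small that orbits in $\mathcal N$ follow the Markov transitions or the tongue, and pass through $\cL$ when they follow the tongue.

\begin{proposition}\label{p.escape}
There is $\chi_2>0$, depending only on $f_0$ and $d$, such that the set $\Omega_T$ of points whose first $T$ iterates lie in $\mathcal N$ has area at most $e^{-\chi_2T}$ for large $T$. The same holds for $g^{-1}$.
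\end{proposition}

\begin{proof}
Put $L=\chi_1T$, and stop the orbit of each point of $\Omega_T$ when its length reaches $L$. Up to that time, the Jacobian and its inverse are at most $Ce^{2\alpha L}$. Choose $k$ with
$$\frac{cL}{6D}\leq s_k\leq\frac{cL}{3D}.$$
We show that each stopped orbit visits one of three sets of area at most $Ce^{-cL/(12D)}$. Pulling these sets back gives $\Leb_2(\Omega_T)\leq CTe^{2\alpha L-cL/(12D)}$. This suffices, since $\alpha=\eta^3$ is small.

Split the stopped orbit into the piece before its first visit to $\cL$, a chain, and the piece after its last visit.

\smallskip
\emph{Case 1: the first or the last piece has length at least $L/3$.} Since $\sum P_w^\theta$ converges, the points at which such a piece starts have area at most $Ce^{-cL}$. In the remaining cases the chain has $N\geq L/3$.

\smallskip
\emph{Case 2: some $a\in\cA_k$ is at distance at least $Ds_k$ from both boundary sites.} We count the possible cells of $a$ at level $k$. By $(Q_i)$ and \eqref{e.normal}, a quiet step $i$ leads from a given cell to at most $\lambda_i^{-2-\nu}$ cells. Any step leads to at most $\lambda_i^{-40}$ cells. There are at most $2^k$ choices for the set of quiet steps. By Lemma \ref{l.quiet}, the number of possible cells is at most
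$$C2^k\rho_k^{-2-\nu-12000D\sqrt\eta}\leq\rho_k^{-5/2}.$$
So $z_a$ lies in a fixed set of area at most $\rho_k^{1/2}\leq e^{-cL/(12D)}$.

\smallskip
\emph{Case 3: there is no such site.} Then one $k$-edge $e$, with ends $a<b$, has length at least $N-2Ds_k$. By \eqref{e.det}, and because principal minors are at most $1$, we have $|\det\cH_e|\geq e^{-\Delta_k}$. Hence
$$|\partial y_a/\partial x_b|\leq e^{-(1-2c)N+2Ds_k+\Delta_k}.$$
By Lemma \ref{l.bvp}, the $k$-code and the pair $(x_a,x_b)$ determine $z_a$. So the points $z_a$ with a given code have area at most $C$ times this bound. By \eqref{e.loss} and $(E_k)$, the sum over all codes is at most
$$C\sum e^{-\theta N+(1-c)\Delta_k}\,e^{-8cN+c\Delta_k+2Ds_k}\leq Ce^{-7cL/3+3Ds_k}\leq Ce^{-cL}.$$

The argument for $g^{-1}$ is the same, with the orbit stopped in the past.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
We let $k_*=k$ vary. Given a small $V_{<k}$, let $I_k$ be the interval of parameters defined by \eqref{e.t}. Let $\mathcal P_k$ be the set of $t\in I_k$ for which $V$ is good at all levels, starting from $k$.

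By the proof of Theorem \ref{t.est} and Fubini's theorem, the conditional expectation of $\Leb_1(I_k\setminus\mathcal P_k)$ is at most $C\rho_k^2\lambda_k^3$. Now apply Markov's inequality and the Borel--Cantelli lemma. Almost surely, if $V$ is small, then for all large $k$
$$\Leb_1(I_k\setminus\mathcal P_k)\leq\rho_k^2\lambda_k^{5/2}=\rho_{k+1}^2\lambda_k^{1/2}.$$
We also have $|t_V-t_{V_{<k}}|\leq C\|V_{\geq k}\|_\infty\leq C\rho_k^2$ for large $k$. So $I_k$ contains $(t_V,t_V+\rho_k^2]$, provided the constant in \eqref{e.t} is large enough.

Let $\mathcal P$ be the set of $t>t_V$ which lie in $\mathcal P_k$ for some large $k$. For $\rho_{k+1}^2\leq\varepsilon\leq\rho_k^2$ we obtain
$$\Leb_1\big((t_V,t_V+\varepsilon]\setminus\mathcal P\big)\leq\varepsilon^{1+\eta/5}\leq\varepsilon^{1+\alpha}.$$

For $t\in\mathcal P$, assertions (a) and (b) are Propositions \ref{p.exp} and \ref{p.escape}. To prove (c), we pass from the escape rate to the dimension as in \cite{SW}. Let $W$ be the set of points whose forward orbit stays $\delta/2$-close to $\widehat R$. Let $e^\beta$ be a Lipschitz constant for all maps close to $f_0$ and for their inverses. The $\frac\delta2e^{-\beta T}$-neighborhood of $W$ is contained in $\Omega_T$. So $W$ has upper box dimension at most $2-\chi_2/\beta$. Since
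$$W^s(\Lambda_g)\subset\bigcup_{n\geq0}g^{-n}(W),$$
we get $\HD(W^s(\Lambda_g))\leq2-\chi_2/\beta$. The unstable set is treated in the same way. We take $\chi=\min\{c\chi_1,\chi_2,\chi_2/\beta\}$.

Finally, $V_0$ was arbitrary in \eqref{e.V}. So every translate of the exceptional set is null for the law of $\sum_{k\geq1}V_k$, and the conclusion holds for almost every small $V\in\mathcal B^r$.
\end{proof}

\end{document}
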